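\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}_\varphi}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\title[Coercivity of weighted Kohn Laplacians]{Coercivity of weighted Kohn Laplacians:\\ arbitrary plurisubharmonic weights, in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a plurisubharmonic weight on $\C^n$ and let $\Box_{\varphi,q}$ be the weighted Kohn Laplacian on $(0,q)$-forms. We determine, up to logarithmic factors, how large $\mu$ can be in the estimate
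\[
\Box_{\varphi,q}+1\geq\mu^2 .
\]
The answer is that $1/\mu(z)$ is the radius of the largest $q$-dimensional holomorphic graph near $z$ on which $\varphi$ is pluriharmonic up to a bounded error. The degree is arbitrary, and there is no polynomial, doubling or finite type hypothesis. A logarithmic loss is unavoidable.

The result follows from a holomorphic uncertainty principle valid on every pseudoconvex open set. The same principle gives an estimate for the $\dbar$-Neumann problem on all bounded pseudoconvex domains with $C^2$ boundary, of finite or infinite type. On smooth domains it shows that Catlin's necessary condition gives the supremum of the orders of subellipticity in every degree.

The proof combines a Monge--Amp\`ere equation with a bound on the branching of random complete intersections.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and goal of the paper}
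H\"ormander's method \cite{Hor} solves the $\dbar$-equation with a weight $\varphi$ when the complex Hessian of $\varphi$ is positive enough at every point. The weights that come from weakly pseudoconvex domains violate this hypothesis, and one wants to know how much positivity survives. This is measured by coercivity estimates for the weighted Kohn Laplacian $\Box_{\varphi,q}$. Such estimates govern its spectrum and, when $q=1$, the decay of the weighted Bergman kernel \cite{Chr,DA1}.

For Schr\"odinger operators, the uncertainty principle of Fefferman and Phong \cite{Fef} answers the analogous question in terms of the largest cubes on which the potential is negligible. Results of this kind for $\Box_{\varphi,q}$ are known for doubling weights in one variable \cite{Chr}, for Hessians with comparable eigenvalues \cite{DA1}, and for decoupled weights \cite{HH,BH}. Dall'Ara \cite{DA2} treated sums of squares of monomials in $\C^2$ by means of a one-variable \emph{holomorphic uncertainty principle}. He suggested that a more general principle should hold, and not only for polynomial weights.

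There is a parallel question for domains. Catlin proved that $q$-dimensional complex manifolds close to the boundary limit the order of a subelliptic estimate on $(0,q)$-forms \cite{Cat1}. He also proved that finite type implies an estimate of some order, in general far smaller \cite{Cat2}. See \cite{CD} for the gap between the two results, and \cite{KZ} for necessary conditions at points of infinite type. Dall'Ara and Mongodi \cite{DM} developed the uncertainty principle further and found the sharp order for a class of special domains in dimension at most five.

Our goal is to prove the general principle. We show that holomorphic $q$-dimensional balls are the only obstruction to coercivity in degree $q$, up to logarithms, for all weights and all degrees.

For a general weight there is no algebra to exploit, and the qualitative statement is false. Plurisubharmonic functions are dual to positive currents rather than to complex manifolds, and there are polynomial hulls and closed currents with no analytic structure at all \cite{Sto,Duj2}. The main point of the paper is that this phenomenon is only logarithmic: at resolution $\eta$ it can shrink the manifolds by at most a power of $\log(1/\eta)$.

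\subsection{Structure of the paper}
Section \ref{sec-def} contains the definitions and the statements, and Section \ref{sec-outline} describes the proofs and the origin of the tools. Section \ref{sec-mass} proves an inequality between Monge--Amp\`ere masses. From it we derive the uncertainty principle in Section \ref{sec-hup}, and the operator estimates in Section \ref{sec-energy}.

\section{Definitions and statement of the results}\label{sec-def}

Throughout, $1\le q\le n$. The letters $c,C$ denote positive constants that depend only on $n$, unless we say otherwise. If $U\subseteq\C^n$ is open, $U_\eta$ is the set of points at distance greater than $\eta$ from $\C^n\setminus U$.

\subsection{Weighted Kohn Laplacians and $\mu$-coercivity}
For a real $C^2$ function $w$, let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of its complex Hessian $H_w$, and put
\[
S_q(w):=\lambda_1+\dots+\lambda_q .
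\]
This is the smallest trace of $H_w$ on a $q$-dimensional subspace. It is therefore a concave function of $H_w$.

Let $\varphi$ be a $C^2$ plurisubharmonic weight. For a $(0,q)$-form $u=\sum'_Ju_J\,d\bar z_J$ we put $\|u\|_\varphi^2=\int\sum'_J|u_J|^2e^{-2\varphi}$. The \emph{weighted Kohn Laplacian} $\Box_{\varphi,q}=\dbar\dbar^*_\varphi+\dbar^*_\varphi\dbar$ has quadratic form $\En(u)=\|\dbar u\|^2_\varphi+\|\dbar^*_\varphi u\|^2_\varphi$. On $\C^n$, smooth compactly supported forms are dense in the form domain and satisfy the Morrey--Kohn--H\"ormander formula
\begin{equation}\label{MKH}
\En(u)={\sum_J}'\sum_j\Big\|\frac{\partial u_J}{\partial\bar z_j}\Big\|_\varphi^2+2\int(H_\varphi u,u)e^{-2\varphi}.
\end{equation}
Here $(H_wu,u):=\sum'_K\sum_{j,l}w_{z_j\bar z_l}u_{jK}\overline{u_{lK}}\ge S_q(w)|u|^2$.

On a bounded pseudoconvex domain $\Omega$ with $C^2$ boundary, call $u$ \emph{admissible} if it is $C^1$ on $\overline\Omega$ and lies in the domain of $\dbar^*$. For such forms \eqref{MKH} holds with $\geq$ in place of $=$. Neither version requires the weight to be plurisubharmonic. See \cite{Has,Str2}.

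\begin{dfn}
The operator $\Box_{\varphi,q}+1$ is \emph{$\mu$-coercive} if $\En(u)+\|u\|^2_\varphi\ge\|\mu u\|_\varphi^2$ for every $u$ in the form domain.
\end{dfn}

\subsection{Flat balls}
\begin{dfn}
A \emph{$q$-ball} of radius $r$ and center $p$ is a set of the form
\[
\Sigma=\{(\zeta,\sigma(\zeta)):\ \zeta\in\C^q,\ |\zeta|<r\}
\]
in some unitary coordinates with origin at $p$, where $\sigma$ is holomorphic, $\sigma(0)=0$ and $\|d\sigma\|\le1$. It is \emph{flat} for $\varphi$ if $|\varphi-H|\le1$ on $\Sigma$ for some pluriharmonic function $H$ on $\Sigma$.
\end{dfn}

Flat balls limit the positivity of every bounded perturbation of $\varphi$. Indeed, suppose that $|w-\varphi|\le1$ and $S_q(w)\ge\kappa>0$ on a flat $q$-ball. Then $w-H-\kappa|z-p|^2/q$ is subharmonic on it for the induced metric, and the maximum principle gives $\kappa\le4q/r^2$.

\subsection{Our results}
Our main result is a converse to this remark. The parameter $\gamma$ serves to localize the hypothesis, and can be taken to be $-\infty$ on a first reading.

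\begin{thm}[Holomorphic uncertainty principle]\label{thm-hup}
Let $U\subseteq\C^n$ be a pseudoconvex open set, $0<\eta\le r$ and $\gamma\in[-\infty,\infty)$. Let $\varphi$ be a locally Lipschitz plurisubharmonic function on $U$ with $|\nabla\varphi|\le1/\eta$. Assume that $\{\varphi>\gamma-1\}$ contains no flat $q$-ball of radius $r$.

Then there is $w\in C^\infty(U_\eta)$ such that $|w-\max\{\varphi,\gamma\}|\le1$ and $S_q(w)\ge0$ on $U_\eta$, and
\[
S_q(w)\ge\frac{c}{r^2\log^{2q+4}(2+r/\eta)}\qquad\text{on }U_\eta\cap\{\varphi>\gamma+1\}.
\]
\end{thm}

The theorem has content even when $\varphi=0$. For instance, let $x$ lie in the polynomial hull $\widehat K$ of a compact set $K$, at distance $d>0$ from $K$. Take $q=1$ and apply the local maximum principle on $\widehat K$ \cite{Sto} to $w$. It follows that every pseudoconvex open set containing the $2\eta$-neighborhood of $\widehat K$ contains a disc of radius $cd/\log^3(2+d/\eta)$, although $\widehat K$ itself may contain no disc.

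For a weight $\varphi$ on $\C^n$, let $r_q(z)$ be the supremum of the radii of the flat $q$-balls contained in $B(z,2)$, and put
\[
L(z):=\log\Big(2+\sup_{B(z,6)}|\nabla\varphi|\Big).
\]

\begin{thm}\label{thm-coerc}
Let $\varphi$ be any $C^2$ plurisubharmonic weight on $\C^n$.
\begin{enumerate}
\item[(a)] $\Box_{\varphi,q}+1$ is $\mu$-coercive with $\mu=c\,r_q^{-1}L^{-q-2}$.
\item[(b)] If $\Box_{\varphi,q}+1$ is $\mu$-coercive, then $\inf_{B(z,6)}\mu\le C\,r_q(z)^{-1}L(z)$ for every $z$.
\end{enumerate}
\end{thm}

In particular, suppose that $\nabla\varphi$ has polynomial growth. Then the supremum of the exponents $a\ge0$ for which $\mu$ can be a multiple of $(1+|z|)^a$ equals the supremum of those for which $r_q(z)=O(|z|^{-a})$.

We do not claim that the exponent $q+2$ is optimal. However, already for $n=1$ it cannot be replaced by any number less than $1/2$ (Section \ref{sec-example}).

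\subsection{Estimates for the $\dbar$-Neumann problem}
Let $\Omega$ be a bounded pseudoconvex domain with $C^2$ boundary, let $d_\Omega$ be the distance to $\partial\Omega$, and let $q\le n-1$. We write $Q(u)=\|\dbar u\|^2+\|\dbar^*u\|^2$ for the unweighted energy. Given a ball $B$ centered at $x_0\in\partial\Omega$, let $R_q(\delta;B)$ be the supremum of the radii of the $q$-balls contained in $\{z\in\Omega\cap B:\ d_\Omega(z)<\delta\}$.

\begin{thm}\label{thm-domain}
There are a neighborhood $B'$ of $x_0$ and a constant $C=C(\Omega,B)$ such that
\[
\int_{\{d_\Omega<\delta/20\}}|u|^2\le C\,R_q(\delta;B)^2\log^{2q+4}(1/\delta)\,Q(u)
\]
for all small $\delta$ and all admissible $(0,q)$-forms $u$ supported in $B'$.
\end{thm}

No rate of decay of $R_q$ is assumed, so the estimate also applies at points of infinite type. A \emph{subelliptic estimate of order $\eps$} at $x_0$ is the inequality $\|u\|^2_{H^\eps}\le CQ(u)$ for admissible forms supported near $x_0$.

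\begin{cor}\label{cor-sub}
Let $a_q$ be the supremum of the $a\ge0$ such that $R_q(\delta;B)=O(\delta^a)$ for some ball $B$ centered at $x_0$.
\begin{enumerate}
\item[(a)] At $x_0$, subelliptic estimates on $(0,q)$-forms hold with every order $\eps<a_q$. If $\partial\Omega$ is $C^\infty$, they fail for every $\eps>a_q$.
\item[(b)] If $R_q(\delta;B)\log^{q+2}(1/\delta)\to0$, then a compactness estimate holds near $x_0$: for every $\tau>0$ there is $C_\tau$ with $\|u\|^2\le\tau Q(u)+C_\tau\|u\|^2_{H^{-1}}$.
\end{enumerate}
\end{cor}

The second assertion in (a) is Catlin's necessary condition. We make no claim at $\eps=a_q$, where the estimate can fail \cite{CD}.

\section{Outline of the proofs}\label{sec-outline}

The heart of the matter is the case $\varphi=0$. We must turn the absence of large $q$-balls in $U$ into a bounded plurisubharmonic function with $S_q$ large. Put $k:=n-q$, and let $e^{-N}$ be the resolution.

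\begin{enumerate}
\item A plurisubharmonic function $v$ is approximated by $N^{-1}\log|f|$, with $f$ holomorphic. The current $(dd^c\log|f|)^k$ is an average of $q$-dimensional complete intersections.
\item If $U$ contains no large $q$-ball, these manifolds must branch often over $\C^q$. Their branching is controlled by the mass of the next power of $dd^cv$, with the loss of a factor $N$. This compares the masses of $(dd^cv)^k$ and $(dd^cv)^n$.
\item We choose $v$ to solve a Monge--Amp\`ere equation with a prescribed density. The comparison then says that $\lambda_q(H_v)$ is large on average with respect to that density. The Hahn--Banach theorem gives a single function that works at every point.
\item A weight is within a bounded distance of a pluriharmonic function on certain pseudoconvex sets. We apply the unweighted result on these sets and glue.
\end{enumerate}

Several of these tools have a history. The approximation in (1) is Demailly's \cite{Dem1}, and the averaging formula is that of Shiffman and Zelditch \cite{SZ}. Bounds on ramification were used by Dujardin \cite{Duj1} and de Th\'elin \cite{dT} to produce discs in limits of curves. The auxiliary function in Lemma \ref{lem-branch} is modeled on Ahlfors' proof of Bloch's theorem \cite{Ahl}. Monge--Amp\`ere equations were used to produce positivity by Demailly and P\u aun \cite{DP}, and with a dual object as right-hand side by Chiose \cite{Chi} and Popovici \cite{Pop}. The passage from bounded weights to estimates is Catlin's \cite{Cat2}.

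\section{Estimating Monge--Amp\`ere masses}\label{sec-mass}

Let $dd^c=\frac i\pi\partial\dbar$ and $\beta=dd^c|z|^2$. A \emph{graph of radius $r$} is the graph of a holomorphic map from a ball of radius $r$ in a coordinate $q$-plane to the complementary coordinate plane. Its slope is not restricted. For a smooth plurisubharmonic function $v$ we put
\[
m_j(v;t):=\int_{\{v<-t\}}(dd^cv)^j\wedge\beta^{n-j}.
\]

\begin{prop}\label{prop-mass}
There is $t_0=t_0(n)$ with the following property. Let $D$ be a pseudoconvex open subset of the unit ball that contains no graph of radius $r\le1$, and let $N\ge1$. Let $v\in C(\overline D)\cap C^\infty(D)$ be plurisubharmonic and zero on $\partial D$, with
\begin{equation}\label{osc}
|v(z)-v(z')|\le1\qquad\text{for }z,z'\in\overline D,\ |z-z'|\le e^{-N}.
\end{equation}
Then
\[
m_k(v;t+t_0)\le CNr^2\,m_n(v;t)\qquad\forall t\ge t_0 .
\]
\end{prop}

\subsection{Approximation by holomorphic functions}
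We use the Ohsawa--Takegoshi theorem \cite{OT} in the following form. If $G$ is a pseudoconvex open subset of a unit ball, $\psi$ is plurisubharmonic on $G$ and $p\in G$, there is $f_p\in\mathcal O(G)$ with
\begin{equation}\label{OT}
f_p(p)=e^{\psi(p)},\qquad\int_G|f_p|^2e^{-2\psi}\le C.
\end{equation}

\begin{lem}\label{lem-sections}
Let $G,\psi$ be as above, $E\subseteq G$ and $N\ge1$. Assume that, for every $z\in E$, the ball $B(z,e^{-N})$ lies in $G$ and $|\psi-\psi(z)|\le N$ on it. Then there are at most $e^{CN}$ functions $f_j\in\mathcal O(G)$ such that, for all $z\in E$,
\[
\max_j\sup_{B(z,e^{-N}/2)}|f_j|\le e^{\psi(z)+CN},\qquad\max_j|f_j(z)|\ge e^{\psi(z)-CN}.
\]
\end{lem}

\begin{proof}
By the mean value inequality, every $f_p$ with $p\in E$ satisfies the upper bound. Cauchy's estimates then give $|f_p|\ge e^{\psi(p)}/2$ on $B(p,e^{-C'N})$, for a suitable $C'=C'(n)\geq1$. Let $p$ run over a maximal $e^{-C'N}$-separated subset of $E$.
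\end{proof}

\subsection{Branched coverings without large sheets}
Fix a splitting $z=(z',z'')\in\C^q\times\C^k$ of the coordinates. Let $W$ be a pseudoconvex open set that contains no graph of radius $r\le1$. Let $s:W\to\C^k$ be holomorphic, with $ds$ surjective on $V:=\{s=0\}$. Assume that $J:=\det(\partial s/\partial z'')$ does not vanish identically on any component of $V$. When $k=0$ we understand that $V=W$ and $J=1$.

\begin{lem}\label{lem-branch}
There is a plurisubharmonic function $\psi$ on $V$ such that
\begin{equation}\label{lap}
dd^c\psi\wedge\beta^{q-1}\ge c\,r^{-2}(dd^c|z'|^2)^q\qquad\text{on }V.
\end{equation}
Moreover, if $x\in V$, $\eta\le1$, $B(x,\eta)\subseteq W$ and $|s|\le S$ on $B(x,\eta)$, then
\begin{equation}\label{psi-bound}
\log|J(x)|\le\psi(x)\le k\log S+C\log(2/\eta).
\end{equation}
\end{lem}

\begin{proof}
The manifold $X:=V\setminus\{J=0\}$ is Stein, and $z'$ makes it a Riemann domain over $\C^q$. Let $\delta(x)$ be the radius of the largest ball centered at $x'$ over which $X$ has a section through $x$. Such a section is a graph in $W$, so $\delta\le r$. By Oka's theorem (see \cite[Chapter 2]{JP}), $-\log\delta$ is plurisubharmonic on $X$.

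In the coordinates $z'$, the function $\delta$ is locally $1$-Lipschitz. On the boundary of the maximal ball centered at $x'$ there is a point across which the section does not extend, and $\delta$ decreases at unit speed along the radius to that point. Hence $|\nabla\delta|=1$ almost everywhere. Put
\[
\psi:=\log|J|-\frac12\log\delta+\frac{\delta^2}{8r^2}=\log|J|+g(-\log\delta),\qquad g(t):=\frac t2+\frac{e^{-2t}}{8r^2}.
\]
Since $\delta\le r$, at $t=-\log\delta$ we have $g'\ge1/4$ and $g''=\delta^2/(2r^2)$. Therefore
\[
dd^c\psi\ge\frac1{2r^2}\,d\delta\wedge d^c\delta\qquad\text{on }X.
\]
As $\beta\ge dd^c|z'|^2$, this proves \eqref{lap} on $X$.

The lower bound in \eqref{psi-bound} is clear. For the upper bound let $x\in X$, $\tilde s(z):=s(x+\eta z)/S$, $P:=\partial\tilde s/\partial z''(0)$ and $j:=|\det P|=(\eta/S)^k|J(x)|$. Cauchy's estimates bound the first two derivatives of $\tilde s$ on $B(0,1/2)$, so $j\le C$ and $\|P^{-1}\|\le C/j$. For suitably small $c_1,c_2$ and $|z'|\le c_2j^2$, the map
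\[
z''\mapsto z''-P^{-1}\tilde s(z',z'')
\]
is thus a contraction of the ball $\{|z''|\le c_1j\}$ into itself. Its fixed point is holomorphic in $z'$. Hence $\delta(x)\ge c\eta j^2$, which gives the upper bound on $X$.

In particular, $\psi$ is locally bounded above near $\{J=0\}$. It therefore extends to a plurisubharmonic function on $V$, and \eqref{lap} and \eqref{psi-bound} persist.
\end{proof}

\subsection{Proof of Proposition \ref{prop-mass}}
\subsubsection*{Step 1: approximation}
The set $W:=\{v<-2\}$ is pseudoconvex. By \eqref{osc}, Lemma \ref{lem-sections} applies with $G=D$, $E=W$ and $\psi=Nv$. Let $f$ be the vector whose components are the functions $f_j$ and $z_if_j$, and put $\tilde v:=N^{-1}\log|f|$ on $W$. Then
\begin{equation}\label{close}
|\tilde v-v|\le C_1\quad\text{on }W,\qquad C_1=C_1(n).
\end{equation}
If $x\in W':=\{v<-3\}$, then $B(x,e^{-N})\subseteq W$ and $|f|\le e^{CN}|f(x)|$ on this ball. Since $|f|^2=(1+|z|^2)\sum|f_j|^2$, the complex Hessian $H$ of $\log|f|^2$ satisfies
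\begin{equation}\label{H}
\tfrac14I\le H\ \text{ on }W,\qquad H\le e^{CN}I\ \text{ on }W'.
\end{equation}

\subsubsection*{Step 2: random complete intersections}
Let $A$ be a matrix with $k$ rows and independent standard complex Gaussian entries. Put $s=Af$ and $V=\{s=0\}\subseteq W$. As $f$ has no zeros on $W$, Sard's theorem shows that $ds$ is almost surely surjective on $V$.

Let $\Theta=\omega\wedge\beta^{q-1}$, where $\omega\ge0$ is a $(1,1)$-form with Borel coefficients, and let $h(x,A)\ge0$ be Borel. The Kac--Rice formula (see \cite[Chapter 6]{AW}) reads
\begin{equation}\label{KR}
\EE\int_Vh\,\Theta=\int_W\EE_x[hY]\,dx,\qquad Y\,dx:=\frac1{(\pi|f|^2)^k}\bigwedge_{j=1}^k\Big(\frac i2\,ds_j\wedge d\bar s_j\Big)\wedge\Theta .
\end{equation}
Here $\EE_x$ is the expectation conditioned on $s(x)=0$. Under this conditioning, the rows of $A$ are standard Gaussian vectors in the hyperplane that annihilates $f(x)$. Hence the rows of $ds(x)/|f(x)|$ are independent centered Gaussians with covariance $H(x)$. Taking $h=1$ we get
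\begin{equation}\label{mean}
\EE\int_V\Theta=N^k\int_W\Theta\wedge(dd^c\tilde v)^k .
\end{equation}
Taking for $h$ the indicator of $\{J=0\}$, we see that almost surely $J$ does not vanish identically on any component of $V$.

Now let
\[
h:=N+\big|\log(|J|/|f|^k)\big|+\log(2+\|A\|).
\]
Under $\EE_x$, the quotient $J/|f|^k$ is distributed as the determinant of a standard Gaussian matrix times the square root of a principal minor of $H(x)$. Also $\EE_x\|A\|^2\le e^{CN}$. By \eqref{H}, $\EE_x[h^2]\le CN^2$ for $x\in W'$.

On the other hand, $Y$ is a non-negative polynomial of degree at most $2k$ in $kn$ standard complex Gaussian variables. Norms on a finite-dimensional space are equivalent, so $\EE_x[Y^2]^{1/2}\le C\,\EE_x[Y]$. If $\Theta$ is supported in $W'$, the Cauchy--Schwarz inequality and \eqref{KR} give
\begin{equation}\label{meanh}
\EE\int_Vh\,\Theta\le CN^{k+1}\int_W\Theta\wedge(dd^c\tilde v)^k .
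\end{equation}

\subsubsection*{Step 3: the inequality for $\tilde v$}
Let $t\ge C_1+4$, so that $\{\tilde v<-t\}\Subset W'$. Choose a smooth function $0\le\chi\le1$ equal to $1$ on $(-\infty,-t-1]$ and to $0$ on $[-t,\infty)$, with $|\chi'|,|\chi''|\le C$.

Let $\psi$ be given by Lemma \ref{lem-branch}. Applying \eqref{psi-bound} with $\eta=e^{-N}$ and $S=e^{CN}\|A\||f(x)|$, we find $|\psi-kN\tilde v|\le Ch$ on $V\cap W'$. By \eqref{lap} and integration by parts on $V$,
\begin{align*}
\frac c{r^2}\int_V\chi(\tilde v)(dd^c|z'|^2)^q
&\le kN\int_V\chi(\tilde v)\,dd^c\tilde v\wedge\beta^{q-1}+\int_V(\psi-kN\tilde v)\,dd^c\chi(\tilde v)\wedge\beta^{q-1}\\
&\le C\int_Vh\,\big(1_{\{\tilde v<-t\}}dd^c\tilde v+|\chi''(\tilde v)|\,d\tilde v\wedge d^c\tilde v\big)\wedge\beta^{q-1}.
\end{align*}
We take expectations, using \eqref{mean} and \eqref{meanh}. We then sum over the splittings of the coordinates, noting that the forms $(dd^c|z'|^2)^q$ add up to $\beta^q$.

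To handle the gradient term, let $T:=(dd^c\tilde v)^k\wedge\beta^{q-1}$ and $\chi_1(\tau):=\int_\tau^\infty|\chi''|$. Stokes' theorem gives
\[
\int_W|\chi''(\tilde v)|\,d\tilde v\wedge d^c\tilde v\wedge T=\int_W\chi_1(\tilde v)\,dd^c\tilde v\wedge T\le Cm_{k+1}(\tilde v;t).
\]
We conclude that
\begin{equation}\label{tilde}
m_k(\tilde v;t+1)\le CNr^2\,m_{k+1}(\tilde v;t).
\end{equation}

\subsubsection*{Step 4: return to $v$}
We use the comparison principle \cite{BT}. If $u_1,u_2$ are smooth and plurisubharmonic, $O=\{u_2<u_1\}$ is relatively compact, and $T$ is a wedge product of smooth closed positive $(1,1)$-forms, then $\int_O(dd^cu_1)^j\wedge T\le\int_O(dd^cu_2)^j\wedge T$.

Let $\{u_1,u_2\}=\{v,\tilde v\}$ and $t\ge C_1+4$. By \eqref{close}, the set $\{2(u_2+t)<u_1+t-C_1\}$ contains $\{u_1<-t-3C_1\}$ and is contained in $\{u_2<-t\}$. Hence
\begin{equation}\label{transfer}
m_j(u_1;t+3C_1)\le2^jm_j(u_2;t).
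\end{equation}
Similarly, the set $\{v+t<|z|^2-1\}$ lies between $\{v<-t-1\}$ and $\{v<-t\}$, so
\begin{equation}\label{up}
m_j(v;t+1)\le m_{j+1}(v;t).
\end{equation}
Apply \eqref{transfer}, then \eqref{tilde}, then \eqref{transfer} again, and finally \eqref{up} $q-1$ times. The proposition follows, with $t_0=6C_1+n+4$.\qed

\section{A holomorphic uncertainty principle}\label{sec-hup}

\subsection{The unweighted case}
\begin{prop}\label{prop-core}
Let $G$ be a pseudoconvex open subset of a unit ball that contains no graph of radius $r\le1$, and let $N\ge2$. Then there is a smooth plurisubharmonic function $u$ on $G_{e^{-N}}$ with
\[
0\le u\le1,\qquad S_q(u)\ge cN^{-1}(Nr)^{-2/q}.
\]
\end{prop}

\begin{proof}
Write $G^a:=G_{e^{-a}}$. We may assume that the ball is centered at $0$ and that $G^N\neq\emptyset$. Let $\vartheta$ be a standard radial mollifier supported in a ball of radius $e^{-N-10}$. On $G^{N+9}$ put
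\[
\rho:=(-\log\dist(\cdot,\partial G))*\vartheta+|z|^2-\tau ,
\]
where $\tau\in(N+5,N+6)$ is chosen so that $0$ is a regular value of $\rho$. Then $D:=\{\rho<0\}\Subset G^{N+8}$ is a finite union of smoothly bounded strictly pseudoconvex domains. We have $H_\rho\ge I$ and $\rho\ge-CN$, and $\rho<-1$ on $G^{N+2}$. The first two derivatives of $\rho$ are bounded by $e^{CN}$.

Let $\nu$ be a probability measure on $K:=\overline{G^N}$, and put $g:=\nu*\vartheta$. Then $g$ is supported in $G^{N+1}$, and $g,|\nabla g|\le e^{CN}$. Let $F:=e^{bN}(1+g)$, with $b=b(n)$ to be chosen. By \cite[Theorem 1.1]{CKNS} there is a strictly plurisubharmonic $v\in C^\infty(\overline D)$ with
\begin{equation}\label{MA}
\det H_v=e^vF\ \text{ in }D,\qquad v=0\ \text{ on }\partial D.
\end{equation}

\emph{Bounds for $v$.} By the maximum principle, $v$ lies above smooth subsolutions of \eqref{MA} and below smooth plurisubharmonic supersolutions. Choose $b$ so large that $\det H_{2t_0\rho}\le e^{2t_0\rho+bN}$, with $t_0$ as in Proposition \ref{prop-mass}. Then $2t_0\rho$ is a supersolution. The functions $|z|^2-1-\log\sup F$ and $(\sup F)^{1/n}\rho$ are subsolutions. Thus
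\begin{equation}\label{barriers}
\max\{-CN,\ e^{CN}\rho\}\le v\le2t_0\rho .
\end{equation}
In particular $v<-2t_0$ on the support of $g$.

Let $|\xi|\le e^{-C'N}$, with $C'=C'(n)$ large. Then $F(z)\le eF(z+\xi)$, so $v(\cdot+\xi)-1$ is a subsolution on $D\cap(D-\xi)$. It is at most $v$ on the boundary of this set. This is clear if $z\in\partial D$. If $z+\xi\in\partial D$, it holds because $v(z)\ge e^{CN}\rho(z)\ge-1$. Hence $v(z+\xi)\le v(z)+1$, and \eqref{osc} holds with $C'N$ in place of $N$.

\emph{The $q$-th eigenvalue on average.} Let $\lambda_j$ be the eigenvalues of $H_v$. The density of $(dd^cv)^k\wedge\beta^q$ is at least
\[
c\,\lambda_{q+1}\cdots\lambda_n\ge c\,\lambda_q^{-q}\det H_v\ge c\,\lambda_q^{-q}e^{v+bN}g .
\]
Equation \eqref{MA} also gives $m_n(v;t)\le Ce^{bN-t}$. For $t\ge2t_0$, Proposition \ref{prop-mass} therefore yields
\[
\int_{\{-t-1\le v<-t\}}\lambda_q^{-q}g\le Ce^{t-bN}m_k(v;t)\le CNr^2 .
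\]
By \eqref{barriers}, $CN$ of these layers cover the support of $g$. So $\int\lambda_q^{-q}g\le CN^2r^2$, and Jensen's inequality gives
\[
\int S_q(v)\,g\ge\int\lambda_q\,g\ge\kappa:=c\,(Nr)^{-2/q}.
\]
Since $S_q$ is concave, $\int S_q(v*\vartheta)\,d\nu\ge\int S_q(v)\,g\ge\kappa$.

\emph{Duality.} Let $\mathcal U$ be the convex set of smooth plurisubharmonic functions on $G^{N+1}$ with values in $[-CN,0]$, where $C$ is as in \eqref{barriers}. It contains $v*\vartheta$ for every choice of $\nu$. The set
\[
\mathcal C:=\{h\in C(K):\ h\le S_q(u)\text{ for some }u\in\mathcal U\}
\]
is convex. Suppose that it does not meet the open convex set $\{h:\min_Kh>\kappa/2\}$. Then the Hahn--Banach theorem gives a probability measure $\nu$ on $K$ with $\int h\,d\nu\le\kappa/2$ for all $h\in\mathcal C$. This contradicts what we have just proved. So some $u\in\mathcal U$ has $S_q(u)>\kappa/2$ on $K$, and $1+u/(CN)$ is the required function.
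\end{proof}

\subsection{Proof of Theorem \ref{thm-hup}}
We first pass from graphs to $q$-balls.

\begin{lem}\label{lem-slope}
Let $M\ge1$. A graph of radius $1/M$ lying in a unit ball contains a $q$-ball of radius $c_0/M^2$, where $c_0=c_0(n)\in(0,1)$.
\end{lem}

\begin{proof}
Let $\Gamma(\zeta)=(\zeta,\sigma(\zeta))$, $|\zeta|<1/M$, be the graph. The map $P:=d\Gamma(0)$ is an isomorphism onto a $q$-plane $T$, and $\|P^{-1}\|\le1$. Cauchy's estimates give $\|d^2\Gamma\|\le CM^2$ for $|\zeta|\le1/(2M)$. Hence, on a ball of radius $c/M^2$ in $T$, the differential of $\Gamma\circ P^{-1}$ differs from the inclusion of $T$ by at most $1/10$. The image therefore contains a graph of slope at most $1$ over a ball in $T$ of half that radius.
\end{proof}

Put $\ell:=\log(2+r/\eta)$ and $M:=C_0\ell^{1+q/2}$, with $C_0=C_0(n)$ large. We dilate so that $r=c_0/M^2$; this does not change $\ell$. It is then enough to find $w$ as in the statement with $S_q(w)\ge1$ on $U_\eta\cap\{\varphi>\gamma+1\}$.

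Let $N:=\log(1/\eta)$. Then $2\log C_0\le N\le C\ell\log C_0$. So $N$ and $M/N^{1+q/2}$ are as large as we wish, if $C_0$ is large enough. Put $\theta:=1/20$ and $\varphi_\gamma:=\max\{\varphi,\gamma\}$.

\emph{Local weights.} Fix $p\in\C^n$, and let $G:=U\cap B(p,1)$ and $E:=G_{\eta/2}$. Apply Lemma \ref{lem-sections} to $\psi=m\varphi$, with $3N$ in place of $N$. If $m$ is a large constant multiple of $N$, the errors in that lemma are at most $\theta m$. The functions $h_j:=m^{-1}\log|f_j|$ then satisfy
\begin{equation}\label{hj}
\varphi-\theta\le\max_jh_j\le\varphi+\theta\qquad\text{on }E.
\end{equation}
Define
\[
G^j:=\{z\in E:\ \varphi_\gamma-h_j<10\theta\},\qquad O^j:=\{z\in U_\eta\cap B(p,1/2):\ \varphi_\gamma-h_j<9\theta\}.
\]
The set $G^j$ is pseudoconvex, because $\varphi_\gamma-h_j$ is plurisubharmonic on the pseudoconvex set $E\setminus\{f_j=0\}$. On $G^j$ the function $h_j$ is pluriharmonic, $|\varphi-h_j|\le10\theta$, and $\varphi>\gamma-11\theta$. So every $q$-ball in $G^j$ is flat and lies in $\{\varphi>\gamma-1\}$. By the hypothesis and Lemma \ref{lem-slope}, $G^j$ contains no graph of radius $1/M$.

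If $z\in O^j$, then $|f_j|\le e^{10\theta m}|f_j(z)|$ on $B(z,e^{-3N}/2)$. Cauchy's estimates give $|f_j|\ge|f_j(z)|/2$ on $B(z,e^{-CN})$, for a suitable $C$. Since $|\nabla\varphi_\gamma|\le e^N$, after increasing $C$ we get $O^j\subseteq(G^j)_{e^{-CN}}$.

Proposition \ref{prop-core} now provides a smooth function $u_j$ on $O^j$ with $0\le u_j\le\theta$ and
\[
S_q(u_j)\ge cN^{-1}(M/N)^{2/q}\ge1+40\theta q .
\]
The last inequality holds when $C_0$ is large. Hence
\[
g_{p,j}:=h_j+u_j-40\theta|z-p|^2\qquad\text{satisfies}\qquad S_q(g_{p,j})\ge1\ \text{ on }O^j .
\]

\emph{Gluing.} Let $p$ run over a lattice that comes within $1/10$ of every point. At each point of $U_\eta$, let $g$ be the maximum of the constant $\gamma-2\theta$ and of those $g_{p,j}$ that are defined there. We omit the constant if $\gamma=-\infty$.

By \eqref{hj}, $|g-\varphi_\gamma|\le2\theta$. Indeed, where $\varphi\ge\gamma$ the lower bound is given by a nearest $p$ and a maximizing $j$, and elsewhere it is given by the constant. At a point of $U_\eta\cap\partial O^j$, either $|z-p|=1/2$ or $\varphi_\gamma-h_j=9\theta$. In both cases $\limsup g_{p,j}\le\varphi_\gamma-8\theta$ there.

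We may therefore replace the maximum by the regularized maximum with parameter $\theta$ \cite[Lemma I.5.18]{Dem2}. This gives $w\in C^\infty(U_\eta)$ with $g\le w\le g+\theta$. At each point, $H_w$ dominates a convex combination of the Hessians of those competitors that are within $2\theta$ of $g$. The constant is not among them where $\varphi>\gamma+1$. By concavity, $S_q(w)\ge0$ everywhere and $S_q(w)\ge1$ where $\varphi>\gamma+1$.

Undoing the dilation turns the last bound into $S_q(w)\ge c\,r^{-2}M^{-4}$. This is the assertion of the theorem.\qed

\section{Energy estimates}\label{sec-energy}

\subsection{Lower bounds}
The next lemma is standard. It applies to smooth compactly supported forms on $\C^n$, and to admissible forms on a bounded pseudoconvex domain with $C^2$ boundary.

\begin{lem}\label{lem-twist}
Let $\varphi$ be $C^2$ and plurisubharmonic. Let $w$ be a $C^2$ function near the support of $u$, with $|w-\varphi|\le5$ and $S_q(w)\ge0$. Then
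\[
\int S_q(w)|u|^2e^{-2\varphi}\le C\En(u).
\]
\end{lem}

\begin{proof}
Let $b:=w-\varphi$, $\chi:=e^{b-5}/4$ and $\varphi':=\varphi+\chi$. Let $u_b$ be the $(0,q-1)$-form with coefficients $\sum_jb_{z_j}u_{jK}$. Then
\[
(H_{\varphi'}u,u)=(1-\chi)(H_\varphi u,u)+\chi(H_wu,u)+\chi|u_b|^2,\qquad\dbar^*_{\varphi'}u=\dbar^*_\varphi u+2\chi u_b .
\]
Since $\chi\le1/4$, we have $|\dbar^*_{\varphi'}u|^2\le2|\dbar^*_\varphi u|^2+2\chi|u_b|^2$. Formula \eqref{MKH} for the weight $\varphi'$ gives
\[
2\int\chi S_q(w)|u|^2e^{-2\varphi'}\le\int\big(|\dbar u|^2+2|\dbar^*_\varphi u|^2\big)e^{-2\varphi'} .
\]
This suffices, because $c\le\chi\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-coerc}(a)]
Fix $p$. Let $U=B(p,1)$, $1/\eta=2+\sup_U|\nabla\varphi|$ and $\gamma=-\infty$. Let $r$ be twice the supremum of the radii of the flat $q$-balls in $U$. Affine $q$-balls of radius $\eta$ centered at $p$ are flat, so $\eta\le r\le2$.

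For $z\in B(p,1/2)$ we have $r\le2r_q(z)$ and $\log(2+r/\eta)\le CL(z)$. Theorem \ref{thm-hup} and Lemma \ref{lem-twist} then give
\[
\En(u)\ge c\,\|r_q^{-1}L^{-q-2}u\|_\varphi^2
\]
for all test forms $u$ supported in $B(p,1/2)$.

Choose cutoffs $\chi_p\in C^\infty_c(B(p,1/2))$, with $p$ in a lattice, such that $\sum\chi_p^2=1$ and $\sum|\nabla\chi_p|^2\le C$. Apply the last inequality to $\chi_pu$ and sum, using $\sum\En(\chi_pu)\le C(\En(u)+\|u\|^2_\varphi)$.
\end{proof}

\subsection{Upper bounds}
We combine a test in the spirit of \cite{Cat1} with an Agmon estimate.

\begin{prop}\label{prop-upper}
Let $\Sigma$ be a flat $q$-ball of radius $r$ and center $p$. Assume that $|\nabla\varphi|\le\Lambda/r$ on $B:=B(p,2r)$, with $\Lambda\ge2$. Let $\kappa$ be the infimum of $\En(u)/\|u\|^2_\varphi$ over the nonzero test $(0,q)$-forms in $B$. Then $\kappa\le Cr^{-2}\log^2\Lambda$.
\end{prop}

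Part (b) of Theorem \ref{thm-coerc} follows by applying this to a flat $q$-ball in $B(z,2)$ of radius $r>r_q(z)/2$. Note that $r\le2$, so that $B\subseteq B(z,6)$.

\begin{proof}
We may assume that $p=0$, $r=1$ and $\kappa\ge1$. Write $\Sigma=\{z''=\sigma(z')\}$, with $|\varphi-\operatorname{Re}h(z')|\le1$ on $\Sigma$ and $h$ holomorphic.

The bound $\En\ge\kappa\|\cdot\|_\varphi^2$ also holds for test $(0,q+1)$-forms $y$ in $B$. Indeed, the contractions $y^j$ of $y$ with $\partial/\partial\bar z_j$ satisfy $\sum|y^j|^2=(q+1)|y|^2$, and \eqref{MKH} gives $\sum\En(y^j)\le(q+1)\En(y)$.

Let $y$ be an $H^1_{\rm loc}$ form of degree $q$ or $q+1$ that is annihilated weakly by the Kohn Laplacian in an open set $O\subseteq B$. For real Lipschitz $\chi$ with compact support in $O$, expanding the squares gives
\[
\kappa\|\chi y\|_\varphi^2\le\En(\chi y)=\frac14\int|\nabla\chi|^2|y|^2e^{-2\varphi}.
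\]
Hence the norm of $y$ on $O_{t+\kappa^{-1/2}}$ is at most half of its norm on $O_t$. Iterating, and then using one more cutoff, we obtain
\begin{equation}\label{agmon}
\|\dbar^*_\varphi y\|_{\varphi,O_{1/8}}\le Ce^{-c\sqrt\kappa}\|y\|_{\varphi,O}.
\end{equation}

By \eqref{OT} there is $f\in\mathcal O(B)$ with $f(0)=e^{\varphi(0)}$ and $\|f\|_\varphi\le C$. Let $b_1$ be a radial bump function on $\C^q$ of integral $1$, supported in $\{|z'|\le1/8\}$. The form
\[
a:=f\,b_1(z')\,d\bar z_1\wedge\dots\wedge d\bar z_q
\]
is $\dbar$-closed. The Lax--Milgram lemma gives $u\in H^1_0(B)$ with $\Box_{\varphi,q}u=a$ and $\|u\|_\varphi+\|\dbar u\|_\varphi\le C$. By elliptic regularity $u\in H^2_{\rm loc}$.

The form $y:=\dbar u$ is $\dbar$-closed, and so is $\dbar^*_\varphi y=a-\dbar\dbar^*_\varphi u$. Thus \eqref{agmon} applies to $y$ with $O=B$. It also applies to $u$ with $O=B\cap\{|z'|>1/8\}$.

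Put $\xi:=z''-\sigma(z')$. Let $b_2$ be a radial bump function on $\C^k$ of integral $1$, supported in $\{|\xi|\le1/(2\Lambda)\}$ and bounded by $C\Lambda^{2n}$. Let $\chi(z')$ be a fixed cutoff equal to $1$ for $|z'|\le3/8$ and supported in $\{|z'|<1/2\}$. Define
\[
\Theta:=e^{-h(z')}\chi(z')\,b_2(\xi)\,dz_1\wedge\dots\wedge dz_n\wedge d\bar\xi_1\wedge\dots\wedge d\bar\xi_k .
\]
This form is supported in $B(0,1)$. Only the derivatives of $\chi$ contribute to $\dbar\Theta$, which is therefore supported in $\{|z'|\ge3/8\}$. Flatness and the gradient bound give $|\Theta|+|\dbar\Theta|\le C\Lambda^{2n}e^{-\varphi}$.

By the mean value property in the coordinates $(z',\xi)$, we have $|\int a\wedge\Theta|\ge c|f(0)e^{-h(0)}|\ge c$. On the other hand, $a=\dbar\dbar^*_\varphi u+\dbar^*_\varphi y$, so \eqref{agmon} gives
\[
\Big|\int a\wedge\Theta\Big|\le\Big|\int\dbar^*_\varphi u\wedge\dbar\Theta\Big|+\Big|\int\dbar^*_\varphi y\wedge\Theta\Big|\le C\Lambda^{2n}e^{-c\sqrt\kappa}.
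\]
Hence $\sqrt\kappa\le C\log\Lambda$.
\end{proof}

\subsection{The logarithm cannot be removed}\label{sec-example}
The example uses integer magnetic fluxes, as in \cite{CF}. Let $n=q=1$, let $h>0$ be small, and put $\eta:=e^{-1/h^2}$ and $Z:=h\Z[i]\cap B(0,10)$. Let $\psi$ be a smooth radial subharmonic function equal to $\log|z|$ for $|z|\ge\eta$, and set $\varphi:=\sum_{a\in Z}\psi(\cdot-a)$.

On $B(0,1)$ we have $L\approx h^{-2}$. We also have $r_1\le Ch$ there, since Jensen's formula bounds the Riesz mass of $\varphi$ on the inner half of a flat disc.

If $g$ vanishes on the discs $B(a,\eta)$, the form $u=g\prod_{a\in Z}(z-a)\,d\bar z$ satisfies $\|u\|_\varphi^2=\int|g|^2$ and $\En(u)=\int|\partial g/\partial\bar z|^2$. Take for $g$ a fixed bump function in $B(0,1)$, multiplied by logarithmic cutoffs on the annuli $\{\eta<|z-a|<h/4\}$. Then
\[
\|u\|_\varphi^2\ge c,\qquad\En(u)\le C+\frac{C}{h^2\log(h/4\eta)}\le C.
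\]
So $\mu$-coercivity forces $\inf_{B(0,1)}\mu\le C$. Letting $h\to0$, we see that $\mu=c\,r_1^{-1}L^{-\alpha}$ cannot be valid for all weights if $\alpha<1/2$.

\subsection{Domains}
Constants may now depend on $\Omega$ and $B$.

\begin{proof}[Proof of Theorem \ref{thm-domain}]
We apply Theorem \ref{thm-hup} with
\[
U=\{z\in\Omega\cap B:\ d_\Omega>\delta/100\},\quad\varphi=-\log d_\Omega,\quad\eta=\frac{\delta}{100},\quad\gamma=1+\log\frac1\delta,
\]
and $r=2R_q(\delta;B)$. For small $\delta$ we have $\eta\le r\le C$. The set $\{\varphi>\gamma-1\}$ is contained in $\{d_\Omega<\delta\}$, so the hypothesis holds. Since $\varphi<\gamma+4$ on $U$, the resulting function satisfies $|w-\gamma|\le5$.

Let $\mathbf n$ be the inner unit normal at $x_0$, and let $B'$ be a small ball centered at $x_0$. For $z\in\overline{\Omega\cap B'}$ and small $\delta$, the point $z^*:=z+\delta\mathbf n/20$ satisfies
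\[
\delta/40\le d_\Omega(z^*)\le d_\Omega(z)+\delta/20 .
\]
Thus $z^*\in U_\eta$, and $\varphi(z^*)>\gamma+1$ whenever $d_\Omega(z)<\delta/20$. Now apply Lemma \ref{lem-twist}, with the weight zero, to the function $z\mapsto w(z^*)-\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sub}]
Lemma \ref{lem-twist}, applied to a small multiple of $|z|^2$, gives $\|u\|^2\le CQ(u)$.

(a) Affine balls parallel to the complex tangent space show that $a_q\le1/2$. Let $0<\eps<a_q$, and choose $a>\eps$ and $B$ with $R_q(\delta;B)=O(\delta^a)$. Summing Theorem \ref{thm-domain} over dyadic values of $\delta$ gives $\int d_\Omega^{-2\eps}|u|^2\le CQ(u)$.

We conclude as in \cite{Str1}. Interior ellipticity of $\dbar\oplus\dbar^*$ on Whitney cubes gives
\[
\int d_\Omega^{2-2\eps}|\nabla u|^2\le CQ(u)+C\int d_\Omega^{-2\eps}|u|^2 .
\]
On a bounded Lipschitz domain one has $\|u\|_{H^\eps}\le C(\|d_\Omega^{1-\eps}\nabla u\|+\|u\|)$ for $0<\eps<1$ (see the proof of \cite[Theorem 4.1]{JK}). This proves the subelliptic estimate.

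For the converse we recall Catlin's theorem \cite{Cat1}. Suppose that $\partial\Omega$ is smooth and that a subelliptic estimate of order $\eps$ holds on $(0,q)$-forms in a neighborhood of $x_0$. Let $t_j\to0$, and let $g_j$ map the ball of radius $t_j$ in $\C^q$ holomorphically into a fixed compact subset of that neighborhood. Assume that the $dg_j$ are uniformly bounded, that some $q\times q$ minor of $dg_j(0)$ stays away from zero, and that $\sup d_\Omega\circ g_j=O(t_j^\tau)$. Then $\eps\le1/\tau$.

If $a>a_q$, then for every small $B$ there are $\delta_j\to0$ and $q$-balls of radius $\delta_j^a$ in $B\cap\{d_\Omega<\delta_j\}$. They satisfy Catlin's hypotheses with $\tau=1/a$. Hence $\eps\le a$, and so $\eps\le a_q$.

(b) Choose $\delta$ so that the factor in front of $Q(u)$ in Theorem \ref{thm-domain} is less than $\tau/2$. On the compact set $\{d_\Omega\ge\delta/20\}$, interior ellipticity and interpolation bound the integral of $|u|^2$ by $\frac\tau2Q(u)+C_\tau\|u\|_{H^{-1}}^2$.
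\end{proof}

\begin{thebibliography}{CKNS85}

\bibitem[Ahl38]{Ahl} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem[AW09]{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.

\bibitem[BT82]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem[BH15]{BH} F. Berger and F. Haslinger, \emph{On some spectral properties of the weighted $\dbar$-Neumann problem}, arXiv:1509.08741.

\bibitem[CKNS85]{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. \textbf{38} (1985), 209--252.

\bibitem[Cat83]{Cat1} D. Catlin, \emph{Necessary conditions for subellipticity of the $\dbar$-Neumann problem}, Ann. of Math. \textbf{117} (1983), 147--171.

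\bibitem[Cat87]{Cat2} D. Catlin, \emph{Subelliptic estimates for the $\dbar$-Neumann problem on pseudoconvex domains}, Ann. of Math. \textbf{126} (1987), 131--191.

\bibitem[CD10]{CD} D. Catlin and J. P. D'Angelo, \emph{Subelliptic estimates}, in Complex Analysis, Trends Math., Birkh\"auser, 2010, 75--94.

\bibitem[Chi16]{Chi} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. \textbf{26} (2016), 603--615.

\bibitem[Chr91]{Chr} M. Christ, \emph{On the $\dbar$ equation in weighted $L^2$ norms in $\C^1$}, J. Geom. Anal. \textbf{1} (1991), 193--230.

\bibitem[CF05]{CF} M. Christ and S. Fu, \emph{Compactness in the $\dbar$-Neumann problem, magnetic Schr\"odinger operators, and the Aharonov--Bohm effect}, Adv. Math. \textbf{197} (2005), 1--40.

\bibitem[Dal15a]{DA1} G. M. Dall'Ara, \emph{Pointwise estimates of weighted Bergman kernels in several complex variables}, arXiv:1502.00865.

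\bibitem[Dal15b]{DA2} G. M. Dall'Ara, \emph{Coercivity of weighted Kohn Laplacians: the case of model monomial weights in $\C^2$}, arXiv:1502.02598.

\bibitem[DM23]{DM} G. M. Dall'Ara and S. Mongodi, \emph{Sharp subelliptic estimates in the $\dbar$-Neumann problem via an uncertainty principle}, arXiv:2310.18246.

\bibitem[dT04]{dT} H. de Th\'elin, \emph{Sur la laminarit\'e de certains courants}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004), 304--311.

\bibitem[Dem92]{Dem1} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[Dem12]{Dem2} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DP04]{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004), 1247--1274.

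\bibitem[Duj03]{Duj1} R. Dujardin, \emph{Laminar currents in $\mathbb P^2$}, Math. Ann. \textbf{325} (2003), 745--765.

\bibitem[Duj10]{Duj2} R. Dujardin, \emph{Wermer examples and currents}, Geom. Funct. Anal. \textbf{20} (2010), 398--415.

\bibitem[Fef83]{Fef} C. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. \textbf{9} (1983), 129--206.

\bibitem[Has14]{Has} F. Haslinger, \emph{The $\dbar$-Neumann problem and Schr\"odinger operators}, De Gruyter, 2014.

\bibitem[HH07]{HH} F. Haslinger and B. Helffer, \emph{Compactness of the solution operator to $\dbar$ in weighted $L^2$-spaces}, J. Funct. Anal. \textbf{243} (2007), 679--697.

\bibitem[H\"or65]{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\dbar$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem[JP00]{JP} M. Jarnicki and P. Pflug, \emph{Extension of holomorphic functions}, De Gruyter, 2000.

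\bibitem[JK95]{JK} D. Jerison and C. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. \textbf{130} (1995), 161--219.

\bibitem[KZ12]{KZ} T. V. Khanh and G. Zampieri, \emph{Necessary geometric and analytic conditions for general estimates in the $\dbar$-Neumann problem}, Invent. Math. \textbf{188} (2012), 729--750.

\bibitem[OT87]{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

\bibitem[Pop16]{Pop} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. \textbf{364} (2016), 649--655.

\bibitem[SZ99]{SZ} B. Shiffman and S. Zelditch, \emph{Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys. \textbf{200} (1999), 661--683.

\bibitem[Sto07]{Sto} E. L. Stout, \emph{Polynomial convexity}, Birkh\"auser, 2007.

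\bibitem[Str97]{Str1} E. J. Straube, \emph{Plurisubharmonic functions and subellipticity of the $\dbar$-Neumann problem on non-smooth domains}, Math. Res. Lett. \textbf{4} (1997), 459--467.

\bibitem[Str10]{Str2} E. J. Straube, \emph{Lectures on the $L^2$-Sobolev theory of the $\dbar$-Neumann problem}, European Mathematical Society, 2010.

\end{thebibliography}

\end{document}
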